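# Steered Rounding for $k$-Means Clustering with Outliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $k$-means clustering with outliers, we choose $k$ centers and discard $z$ points as noise. Im, Montazer Qaem, Moseley, Sun and Zhou turn an $\alpha$-approximation for $k$-means into a $9\alpha$-approximation that discards $2z$ points, provided that all optimal clusters are large. Without such an assumption, the best known ratio that respects both budgets is $53.002+\epsilon$. We give randomized polynomial-time algorithms with ratio $3.5+\epsilon$ in Euclidean space and $4+\epsilon$ in general metrics. They use at most $k$ centers, discard exactly $z$ points, and assume nothing about the input. Both ratios also improve on the best known ones for $k$-means *without* outliers, and the second is within 1.5% of the hardness bound $1+8/e$. The same method gives $2+\epsilon$ for $k$-median with outliers.

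## 1 Introduction

The $k$-means objective charges each point its squared distance to the nearest center, so a few remote points can dictate where the centers go. The standard remedy, due to Charikar et al. (2001), lets the algorithm discard a prescribed number of points.

**Definition 1 ($k$-Means with Outliers).** The input is a set $X$ of $n$ points and a set $F$ of candidate centers in a metric space with distance $d$, together with integers $k$ and $z$. For $C\subseteq F$, let $f_z^X(C)$ be the sum of the $n-z$ smallest values $d(j,C)^2$, $j\in X$. The goal is to minimize $f_z^X(C)$ subject to $|C|\le k$, and $Opt$ denotes the minimum. In the Euclidean problem, $F$ may be the whole space.

Im et al. (2020) remove noise first and then call any $\alpha$-approximation for $k$-means. Their main theorem gives $f^X_{2z}(C)\le 9\alpha\cdot Opt$ when every optimal cluster has at least $3z$ points. In general, their algorithm may discard $3kz+2z$ points. We ask how small the ratio can be with no extra outliers and no assumption.

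### 1.1 Our Results and Contributions

**Small Ratios with Exact Budgets:** The table lists the best polynomial-time ratios known to us, omitting an additive $\epsilon$.

| Problem | Previous, $z=0$ | Previous, any $z$ | This paper, any $z$ |
|---|---|---|---|
| Euclidean $k$-means | $11/3$ | $53.002$ | $\mathbf{3.5}$ |
| Metric $k$-means | $4.9$ | $53.002$ | $\mathbf{4}$ |
| Metric $k$-median | $1+2/e$ | $6.994$ | $\mathbf{2}$ |

Our guarantee is stronger than that of Im et al. even if their algorithm is given an exact $k$-means solver.

**What We Do Not Prove:** Metric $k$-means is NP-hard to approximate within a factor below $1+8/e\approx3.943$, already for $z=0$ (Jain et al., 2002). The ideal theorem would attain this value for all $z$, and we fall short of it by about $0.057$. Our running time is a polynomial of very high degree, so the algorithm does not compete with near-linear-time methods in practice.

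### 1.2 Comparison to the Previous Work

**Algorithms for $k$-Means with Outliers:** Jiang and Zhou (2026) sharpen the reduction of Im et al. to $5.98\alpha$ with exactly $z$ outliers, still assuming clusters of size $3z$. For arbitrary inputs, Chen (2008) gave the first constant ratio for $k$-median with outliers. Krishnaswamy et al. (2018) obtained $53.002$ for $k$-means, and Gupta et al. (2021) obtained $6.994$ for $k$-median. Our first step adapts the preprocessing of Krishnaswamy et al., which descends from Li and Svensson (2016). Our last step is their iterative rounding. We prove the versions that we need.

**Rounding Without Outliers:** The ratios $11/3$ and $4.9$ are due to Byrka et al. (2026b) and Anand et al. (2026). We build on the process of Byrka et al. (2026a), which opens a random center, deletes fractional centers that rely on it, and tracks a potential for each point. OpenAI (2026) reaches $1+2/e$ for $k$-median by tapering the deletions with distance and letting the potential depend on the surviving mass. We use both ideas, with different functions and inequalities for squared distances.

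These rounding algorithms open $k+O(1)$ centers and then remove the surplus by the reduction of Li and Svensson. With outliers, such a surplus can trivialize the instance. For example, place $N\gg n$ new points on every candidate and keep the number of served points at $kN+n-z$. The problem is unchanged for $k$ centers, but has cost zero for $k+1$. Our main new ingredient is a way to meet both budgets exactly.

### 1.3 Overview of Our Algorithm

We round a linear program by random moves that preserve, in expectation, the number of centers and the number of served points. These two numbers form a martingale in the plane. We measure it in a norm whose unit ball consists of deviations that some cheap fractional solution can cancel.

In this norm the moves have bounded total variation. So the small moves concentrate, and the large moves have bounded total rate. We never make a large move outright, but apply large moves fractionally, a constant number of times, to steer. At the end, a small admixture of another fractional solution cancels the remaining deviation. Only a small part of the cost is then fractional, and we round that part with a constant-factor loss.

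### 1.4 Other Related Work

Fast algorithms that exceed one of the budgets are given by Bhaskara et al. (2019) and Grunau and Rozhoň (2022). Agrawal et al. (2023) and Jaiswal and Kumar (2023) reduce to the outlier-free problem with almost no loss, in time exponential in $z$.

## 2 Preliminaries

For any finite Euclidean set, the mean of $t$ uniform samples has expected 1-means cost $1+1/t$ times the optimum (Inaba et al., 1994). So, at a loss of $1+\epsilon$, we may take $F$ to be the means of all multisets of $\lceil1/\epsilon\rceil$ input points. Henceforth $F$ is finite, and its elements, called *facilities*, are distinct points.

If $Opt=0$, we choose the $k$ facilities on which the most points lie. Otherwise we guess $U\in[Opt,2\,Opt]$ by trying powers of two.

A *fractional solution* $\xi$ has masses $y_i\in[0,1]$ for $i\in F$. For each point $j$ it has a probability vector of *flows* $x_{ij}$ on $F\cup\{\bot\}$, where $\bot$ means discarded, and $x_{ij}\le y_i$ for $i\in F$. Its *count* is $\sum_i y_i$ and its *coverage* is $\sum_j(1-x_{\bot j})$. The *star* of $i$ is $Y_i=\sum_jx_{ij}d(i,j)^2$, and the *cost* is $\sum_iY_i$. The *length* of a positive flow $x_{ij}$ is $d(i,j)$.

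**Notations:** We fix a small constant $\epsilon$, and then a much smaller constant $\rho$. Constants in $O(\cdot)$ depend on neither, and constants in $O^*(\cdot)$ may depend on $\epsilon$. We write $o(1)$ for a quantity that tends to $0$ with $\rho$, for fixed $\epsilon$ and uniformly in the input. Balls $B(j,r)$ are closed, and $t_+=\max(t,0)$.

**Lemma 1.** *Given weights $w_a\ge0$ and fractions $f_a\in[0,1]$ for $N$ items, one can compute a distribution over at most $N+1$ subsets that contains each item $a$ with probability $f_a$, such that every subset has weight at most $\sum_af_aw_a+\max_aw_a$.*

## 3 The Steered Rounding Algorithm

**Theorem 1.** *For every fixed $\epsilon>0$, a randomized polynomial-time algorithm outputs at most $k$ centers $C$ such that, with probability at least $1/2$,*

- *$f_z^X(C)\le(3.5+\epsilon)\,Opt$ in Euclidean space of any dimension;*
- *$f_z^X(C)\le(4+\epsilon)\,Opt$ in any metric space with a finite set of candidates.*

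**Corollary 1.** *Metric $k$-median with outliers has a randomized polynomial-time $(2+\epsilon)$-approximation.*

The algorithm has a parameter $\theta\in(0,1)$, which defines the taper
$$\kappa(t)=1-\min\Big\{1,\frac{(t-\theta)_+}{1-\theta}\Big\}^2 .$$
The analysis uses a polynomial $h$ that is concave, nondecreasing and at least $1$ on $[0,1]$. Hidden constants may depend on $\theta$ and $h$. The following condition isolates the inequality that determines the ratio.

**Definition 2 (Admissible Pair).** Take a point $j$, a number $\mu\in(0,1]$, and a distribution on $F$ with expectation $\mathbb E$. Put $d_i=d(i,j)$ and $A=\mathbb E\,d_i^2$. For each $i$ take $r_i>0$, $t_i\in[0,r_i]$ and $0\le w_i\le\mathbb E_l[1-\kappa(d(i,l)/r_i)]$. With $h$ and $h'$ evaluated at $\mu$, let
$$\Psi_i=w_i(d_i+t_i)^2+(1-w_i)(hd_i^2+\mu h'A)+(1-\mu+\mu w_i)\frac{h'}2(d_i^2+A)\,\kappa(t_i/r_i).$$
The pair $(\theta,h)$ is *admissible* if every such choice satisfies
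$$\mu\,\mathbb E\,\Psi_i\le\big((1+\mu)h+\mu h'-1\big)A.$$

**Theorem 2.** *If $(\theta,h)$ is admissible, then $k$-means with outliers has a randomized polynomial-time $(h(1)+\epsilon)$-approximation.*

Appendix E gives admissible pairs with $h(1)=4$ for all metrics and $h(1)=3.5$ for Euclidean metrics, which proves Theorem 1. The rest of this section describes the algorithm behind Theorem 2. All proofs are in the supplementary material.

### 3.1 A Sparse Instance

For $j\in X$ let
$$R_j=\sup\{r:\ |X\cap B(j,\epsilon r)|\cdot r^2\le\rho U\}.$$
In particular $R_j^2\le\rho U$. We guess centers $S_0$, a set $X_0$ of points that they serve, and a disjoint set $X'$ of points still to be decided. Put $m=n-z-|X_0|$.

The linear program minimizes the cost of a fractional solution for $X'$ under these constraints:

- the count is at most $k$ and the coverage is at least $m$;
- $y_i=1$ for $i\in S_0$, and $Y_i\le\rho Uy_i$ for $i\notin S_0$;
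- the flows of each point $j$ have length at most $R_j$.

Let $\xi_0$ be an optimal solution and $LP$ its cost.

**Lemma 2.** *One can list polynomially many triples $(S_0,X_0,X')$, one of which satisfies $f^{X_0}_0(S_0)+LP\le(1+O(\epsilon))\,Opt$.*

**Lemma 3.** *In any fractional solution, $\sum_jx_{ij}R_j^2\le3\rho Uy_i+9\epsilon^{-2}Y_i$ for all $i\in F$.*

We assume $|S_0|<k$, since otherwise $S_0$ is already good enough.

### 3.2 Moves

A *state* is a fractional solution together with a set $S\supseteq S_0$ of *open* facilities, each of mass $1$. The other facilities of positive mass are *alive*. Until the end of this subsection, facility indices and masses of sets refer to alive facilities, whose total mass we assume exceeds $1$.

For a point $j$, let $\mu_j$ be its total flow to alive facilities, $D_j$ the cost of that flow, and $B_j$ the cost of its flow to $S$. We track
$$\Phi=\sum_j\big(h(\mu_j)D_j+B_j\big),\qquad D=\sum_jD_j,\qquad V=\sum_j\mu_jB_j .$$

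**Cores:** Let $\delta_c$ be the least radius with $y(B(c,\delta_c))\ge1-\epsilon$. Scan the facilities $c$ with $y(B(c,\delta_c/\epsilon))\le1$ in order of increasing $\delta_c$. Keep the set of facilities in $B(c,\delta_c)$ as a *core* if it is disjoint from the earlier cores. Let $c(i)$ be the center of the core containing $i$, or $i$ itself if there is none.

**Deletion Fractions:** Fix a set $H$ of discouraged facilities. Let $\tilde d(i,q)$ be $d(c(i),q)$, multiplied by $3/\theta$ if $q\in H$. Put $K_i(q)=\kappa(\tilde d(i,q)/r_i)$, where $r_i$ is the largest radius for which
$$\sum_qy_qK_i(q)=1 .$$
It exists by continuity.

**The Move of $q$:** This move has *rate* $y_q$. It opens $q$ and multiplies every other alive mass $y_i$ by $1-K_i(q)$. To describe its effect on a point $j$, we drop the index $j$.

A fraction $\iota=x_q/y_q$ of the whole flow vector moves to $q$. In the remaining fraction, the flow $x_iK_i(q)$ leaves each alive $i$ and is rerouted as follows. Put
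$$w_i=1-\frac1\mu\sum_lx_lK_i(l).$$
The measure $q\mapsto(y_q-x_q)K_i(q)$ has total $\mu w_i+(1-\mu)$. Call the $\mu w_i$ units with smallest $\tilde d(i,q)$ *near*, and the other $1-\mu$ units *far*. The flow leaving $i$ in the move of $q$ is near or far in the same proportion as the measure at $q$.

- Near flow goes to $q$.
- Far flow is spread over $S\cup\{\bot\}$ in proportion to the point's current flow there. However, any part that would go to an open facility farther from $j$ than $q$ goes to $q$ instead.

The *influence* $I$ of a move is a sum over all the flow that it reroutes. Each unit of flow of $j$ contributes the squared lengths of its old and new connections, plus $D_j+B_j$. Connections to $\bot$ have length zero.

**Two Refinements:** First, we average the move of $q$ over a suitable distribution of sets $H$. Second, we split the averaged move into several moves whose rates sum to $y_q$. In each of them, every core is either deleted entirely or left alone, with its average deletion fraction and its near/far proportions unchanged.

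The result is a family of moves $e$ with rates $p_e$ and outcomes $\xi^e$. The *drift* of a quantity $G$ is $\sum_ep_e(G(\xi^e)-G(\xi))$.

**Lemma 4.** *There is a constant $c_0=O(1)$ with the following property. Suppose that a state has cost at most $U/\epsilon$, and that $Y_i\le\lambda Uy_i$ for all alive $i$, where $\rho\le\lambda\le1$. Suppose that the flows of each $j$ have length at most $c_0\Lambda_0R_j$, and those to alive facilities at most $\Lambda_0R_j$, where $\Lambda_0=O^*(1)$. Then polynomially many moves can be computed such that:*

1. *Count and coverage have drift zero. After any move, the flows of $j$ have length at most $c_0\Lambda_0R_j$.*
2. *Every move has $I_e=O^*(\sqrt\lambda)U$, and $\sum_ep_eI_e=O(U/\epsilon)$.*
3. *The drifts of $D$, $\Phi$ and $V$ are at most $-D$, $\ O(\epsilon)D+O^*(\sqrt\lambda)U$ and $O(\epsilon^{-2})D-\epsilon V/2$, respectively.*

### 3.3 Steering

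Set
$$T=\lceil8\epsilon^{-1}\ln(1/\epsilon)\rceil,\quad \eta=\frac{\epsilon^9}{34T},\quad \tau=\frac\eta{1024},\quad g=\Big\lceil\frac1{\tau\eta}\Big\rceil,\quad \Lambda=c_0^{g+1}.$$
None of these depends on $\rho$. Let $\mathcal P$ be the polytope of fractional solutions that satisfy:

- $y_i=1$ on $S_0$, and $Y_i\le\lambda^*Uy_i$ outside $S_0$;
- the flows of $j$ have length at most $\Lambda R_j$;
- the cost is at most $c_1U/\epsilon$.

The constants $\lambda^*=o(1)$ and $c_1=O(1)$ are fixed in Appendix C.

Let $u(\xi)\in\mathbb R^2$ be the pair (count, coverage) of $\xi$ minus that of $\xi_0$. With $\zeta=1/(2n+2)$, define the convex polygon
$$\mathcal K=u(\mathcal P)+[-\zeta,\zeta]^2 .$$
Compute an approximate John ellipse $E$, centered at the origin, with $E\subseteq\mathcal K\cap-\mathcal K\subseteq2E$. For vectors in this plane, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product whose unit ball is $E$.

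> **Algorithm 1** (one run, for one guess)
>
> 1. Set $\xi\gets\xi_0$ and $S\gets S_0$.
> 2. Repeat until $T|F|$ random steps have been made or the alive mass is at most $1$:
>    - Compute the moves and $v_e=u(\xi^e)-u(\xi)$. Call $e$ *large* if $|v_e|>\eta$, and *small* otherwise. Put $b=\sum_{e\text{ large}}p_ev_e$.
>    - If $\langle u(\xi),b\rangle<-\eta$, make a *correction*: set $\xi\gets\xi+\tau\sum_{e\text{ large}}p_e(\xi^e-\xi)$ and leave $S$ unchanged.
>    - Otherwise make a *random step*: perform each small move $e$ with probability $p_e/|F|$, and do nothing with the remaining probability.
>    - Abort if the cost exceeds $U/\epsilon$, if $Y_s>\lambda^*U/2$ for some $s\in S\setminus S_0$, or if $|u(\xi)|^2+\tau\eta\cdot(\text{number of corrections})>\epsilon^8$.
> 3. Output the centers given by Lemma 6.

**Lemma 5.** *Let $\mathcal G$ be the event that the run does not abort. Then $\Pr[\mathcal G]=1-O(\epsilon)$. On $\mathcal G$ the final state lies in $\mathcal P$ and has $|u|\le\epsilon^4$. Moreover,*
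$$\mathbb E[\Phi\,1_{\mathcal G}]\le h(1)\,LP+O(\epsilon)U,\qquad \mathbb E[(D+V)1_{\mathcal G}]=O(\epsilon^2)U .$$

**Lemma 6.** *From a state in $\mathcal P$ with $|u|\le\epsilon^4$, one can compute $C\supseteq S_0$ with $|C|\le k$ such that the $m$ points of $X'$ nearest to $C$ have total cost at most*
$$(1+\epsilon)\Phi+O(1/\epsilon)(D+V)+O(\epsilon)U .$$

### 3.4 Implementation Details

We describe the algorithm in real arithmetic, but polynomially many bits suffice. After each step, remove exponentially small masses and round the other masses and flows down, sending the lost flow to $\bot$. The resulting errors in cost are negligible compared with $U$. The errors in $u$ are negligible because $\mathcal K$ contains a box of side $2\zeta$.

## 4 Conclusion

Both budgets of $k$-means with outliers can be met exactly, with ratio $3.5+\epsilon$ in Euclidean space and $4+\epsilon$ in general. It remains open whether the general ratio can be lowered to $1+8/e$, and whether $k$-median with outliers admits $1+2/e$. Any better admissible pair would improve our ratios through Theorem 2.

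# Supplementary Material

## A Analysis of the Sparse Instance

*Proof of Lemma 1.* Start from the empty set. Add each item $a$ to the currently lightest $f_a$ fraction of the distribution, splitting at most one set. The weights of two sets never differ by more than $\max_aw_a$, and their mean is $\sum_af_aw_a$. ∎

*Proof of Lemma 2.* Fix an optimal solution $C^*$ and put $c_j=d(j,C^*)$. Call a served point *bad* if $c_j>R_j$.

Repeatedly pick the bad point $j$ with smallest $c_j$ outside the balls chosen so far, and choose the ball $B(j,3\epsilon c_j)$. Stop after $\lceil5/\rho\rceil$ picks, or when no such point remains. Let $S_0$ contain the optimal center nearest to each picked point, and the at most $1/\rho$ optimal centers whose star exceeds $\rho U$. Every point $j'$ in a chosen ball has $d(j',S_0)\le(1+O(\epsilon))c_{j'}$.

The inner balls $B(j,\epsilon c_j)$ of the picked points are disjoint. Indeed, if those of $j$ and of a later $j'$ met, then $d(j,j')\le\epsilon(2c_j+d(j,j'))$, and $j'$ would lie in $B(j,3\epsilon c_j)$.

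Suppose that bad points remain outside the chosen balls, and let $c$ be the last picked value. Each remaining bad point has $c_{j'}\ge c$, so there are at most $U/c^2$ of them.

Give weight $c_j^2$ to each point in the inner ball of a picked $j$. Since $j$ is bad, that ball has weight above $\rho U$, and the total weight exceeds $5U$. A served point $j'$ in it has $c_{j'}\ge c_j/2$, so served points carry weight at most $4U$. The inner balls therefore contain more than $U/c^2$ outliers, all within $(1+\epsilon)c$ of $S_0$. Serve one of these in place of each remaining bad point.

Let $X'$ be the set of points outside the chosen balls. Its served points now give a feasible solution of the linear program. Let $X_0$ be the points of the balls nearest to $S_0$, as many as are now served there. The total cost has grown by a factor $1+O(\epsilon)$. The triple is determined by $S_0$, the picked points and $|X_0|$. ∎

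*Proof of Lemma 3.* Points with $d(i,j)\ge\epsilon R_j/3$ contribute at most $9\epsilon^{-2}Y_i$. Among the other points, let $j^*$ have the largest radius $R$. All of them lie in $B(j^*,\frac23\epsilon R)$, so there are at most $\frac94\rho U/R^2$ of them. Each contributes at most $y_iR^2$. ∎

## B Analysis of the Moves

This section proves Lemma 4. For a fixed point $j$ we drop its index from $x_{ij},\mu_j,D_j,B_j$. We write $d_i=d(i,j)$ and $A=D/\mu$, and let $\mathbb E$ refer to the distribution $x_i/\mu$ on alive facilities. By Lemma 3, every alive $i$ satisfies
$$\sum_jx_{ij}R_j^2=O^*(\lambda)Uy_i. \tag{1}$$

A core center $c$ has $r_c\ge\delta_c/\epsilon$. Hence $d(i,c(i))\le\epsilon r_i$ for all $i$. For small $\epsilon$, also $K_i(q)=1$ whenever $q=i$ or $i$ and $q$ share a core.

If $K_i(l)<1$, then $\theta r_i<(3/\theta)(d(i,l)+\epsilon r_i)$, so $r_i=O(d(i,l))$. Consequently
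$$w_ir_i^2=O(d_i^2+A),\qquad\text{and}\qquad r_i=O(\Lambda_0R_j)\ \text{ if } w_i>0. \tag{2}$$
Summed with rates over all moves, near flow therefore adds cost $O(D)$. Far flow adds cost at most $\mu B$.

**Part 1.** Mass is opened at total rate $\sum_qy_q$, and is deleted at total rate $\sum_iy_i\sum_qy_qK_i(q)=\sum_iy_i$.

Since $\sum_qy_q\iota=\mu$, the flow to $\bot$ loses $\mu x_\bot$. It gains $\sum_ix_i(1-\mu)\cdot x_\bot/(1-\mu)=\mu x_\bot$ from far flow; if $\mu=1$, both terms are zero. Both refinements preserve these averages.

The length bound follows from (2), because far flow is never longer than an existing flow.

**Part 2.** For every $H$, the preceding rates show that $\sum_qy_qI_q$ is at most a constant times the cost.

We claim that a move of $q\in H$ affects alive mass at most $2+y(H)$. Among the facilities $i$ with $K_i(q)>0$, take one that maximizes $t=d(c(i),q)$. Then $\theta r_i>3t$, so the mass outside $H$ within distance $3t$ of $c(i)$ is at most $1$. Every affected facility lies within that distance, unless it belongs to a core of radius above $t$. Such a core contains $q$, so there is at most one, and its mass is at most $1$. This proves the claim, and (1) gives
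$$I_q=O^*(\lambda)(3+y(H))U\qquad(q\in H).$$

Given any probability vector $\pi$ on the alive facilities, take $H=\{q:\pi_q>\sqrt\lambda\,y_q\}$. Then $y(H)\le\lambda^{-1/2}$, and
$$\sum_q\pi_qI_q\le\sqrt\lambda\sum_qy_qI_q+\max_{q\in H}I_q=O^*(\sqrt\lambda)U .$$
By the minimax theorem, some distribution over sets with $y(H)\le\lambda^{-1/2}$ makes every averaged influence $O^*(\sqrt\lambda)U$. Since $I_q=O^*(n)U$ always, the multiplicative weights method (Arora et al., 2012) finds such a distribution in polynomial time.

Finally, influence is affine in the deletion fractions, and deleting a whole core contributes $O^*(\lambda)U$ by (1). Lemma 1, with the cores as items, gives the second refinement.

**Part 3, drift of $D$.** The fractions $\iota$ remove cost at rate $\mu D$. In the remaining fraction, each flow $x_i$ leaves at relative rate at least $1-\mu$. So the drift is at most $-D$.

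**Part 3, drift of $\Phi$.** Consider a move with deletion fractions $\gamma_i$. Put $\Delta=\sum_ix_i\gamma_i$, $\Delta'=\sum_ix_i\gamma_id_i^2$ and $\pi_i=hd_i^2+\mu h'A$. Concavity of $h$ and the inequality $2\gamma_i\gamma_l\le\gamma_i^2+\gamma_l^2$ give
$$h(\mu-\Delta)(D-\Delta')\le hD-\sum_ix_i\gamma_i\pi_i+h'\Delta\Delta',\qquad \Delta\Delta'\le\frac\mu2\sum_ix_i\gamma_i^2(d_i^2+A).$$
As $h$ is nondecreasing, scaling the alive flows by $1-\iota$ multiplies this part of the potential by at most $1-\iota$.

The resulting bound is convex in $\gamma$, so averaging over $H$ does not increase it. For $i$ in a core, the second refinement increases $\sum_ep_e\gamma_i^2$ by at most $\epsilon$, since $K_i=1$ on mass at least $1-\epsilon$. This costs $O(\epsilon)D$. It remains to treat a fixed $H$.

Flow leaves $i$ at relative rate $1-\mu+\mu w_i=1-\mu(1-w_i)$. The average of $K_i$ over this measure is at most its average over the near part. Suppose first that $c(i)=i$ for all $i$. Summing with rates bounds the drift by
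$$D-\mu(hD+B)+\mu B-\sum_ix_i\pi_i+\mu^2\,\mathbb E\Psi_i=\big(1-(1+\mu)h-\mu h'\big)D+\mu^2\,\mathbb E\Psi_i. \tag{3}$$
Here $\Psi_i$ is averaged over $t_i=\tilde d(i,q)$ in the near part, and $t_i=0$ if that part is empty. If no flow of $j$ goes to $H$, admissibility makes (3) nonpositive.

In general there are two perturbations.

- *Discouraged facilities.* They raise $w_i$ above its permitted value by at most $\sum_{l\in H}x_l/\mu$. By (2), lowering $w_i$ accordingly changes (3) by $O^*(R_j^2)\sum_{l\in H}x_l$. By (1), the sum over $j$ is $O^*(\sqrt\lambda)U$.
- *Cores.* For $i$ in a core put $r_i'=(1-\epsilon/\theta)r_i$. Then $\kappa(d(c(i),l)/r_i)\ge\kappa(d(i,l)/r_i')$, so Definition 2 applies with $r_i'$ and $t_i'=t_ir_i'/r_i$. The facility $q$ lies within $t_i'+O(\epsilon)r_i$ of $i$. By (2), this changes (3) by $O(\epsilon)D$.

**Part 3, drift of $V$.** Let $\beta_e$ be the cost that move $e$ adds by rerouting in the remaining fraction, and $\Delta_e$ the amount rerouted. The drift of $\mu B$ is at most
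$$D-\mu^2B+\sum_ep_e(1-\iota)\big[(\mu-\Delta_e)\beta_e-\Delta_eB\big]. \tag{4}$$
We have $\sum_ep_e(1-\iota)\beta_e\le O(D)+\mu B$ and $\sum_ep_e(1-\iota)\Delta_e\ge\mu(1-\mu)$. So (4) is at most $O(D)-(1-\mu)\mu B$, which suffices when $\mu\le1-\epsilon/2$.

Otherwise, let $r$ be the least radius around $j$ that holds $1-\epsilon$ units of its alive flow. Then $r^2\le2D/\epsilon$. There are two cases.

1. *The alive mass in $B(j,10r/\epsilon)$ exceeds $1$.* Any core meeting $B(j,r)$ then has radius $O(r)$, and $r_i=O(r/\epsilon)$ for $i\in B(j,r)$. Far flow from these facilities has rate at most $\epsilon$ and length $O(r/\epsilon)$, so it adds cost $O(D/\epsilon^2)$. Far flow from the other facilities adds at most $\epsilon B$.

2. *That mass is at most $1$.* Every alive $i\in B(j,r)$ then has $\delta_i\le2r$ and is scanned when cores are formed. So some core lies in $B(j,7r)$, and it carries at least $1-2\epsilon$ units of the flow of $j$. Flow leaves this core only in moves that delete all of it, and then $\mu-\Delta_e\le2\epsilon$. Far flow from outside the core adds at most $2\epsilon B$.

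In both cases (4) is at most $O(D/\epsilon^2)-\mu^2B+4\epsilon B\le O(D/\epsilon^2)-\mu B/2$. ∎

## C Analysis of Steering

This section proves Lemma 5. All statements concern a run up to the time it stops or aborts. Such a run makes at most $g$ corrections.

**Invariants.** A move shrinks the star of each alive facility at least in proportion to its mass. A correction is a convex combination of the current solution and outcomes of moves, by (5) below. So it replaces $\Lambda_0$ by $c_0\Lambda_0$, and $\lambda$ by $O^*(\sqrt\lambda)$.

Starting from $\Lambda_0=1$ and $\lambda=\rho$, Lemma 4 thus applies throughout. All flows of $j$ have length at most $\Lambda R_j$, all influences are $o(U)$, and $Y_i\le o(U)y_i$ for alive $i$. We take $\lambda^*=o(1)$ large enough to dominate the last two bounds.

**Claim 1.** *Before every step,*
$$\sum_ep_e|v_e|\le32. \tag{5}$$

*Proof.* For any set $J$ of moves, we show that $\xi+\frac12\sum_{e\in J}p_e(\xi^e-\xi)$ lies in $\mathcal P$.

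Let $\psi$ be a flow or, for alive $i$, one of $y_i$, $1-y_i$, $y_i-x_{ij}$ and $\lambda^*Uy_i-Y_i$. A move decreases $\psi$ by a fraction at most $\iota+\gamma_i$; the exception is $1-y_i$, which decreases only when $i$ opens. In every case
$$\sum_ep_e\big(\psi(\xi)-\psi(\xi^e)\big)_+\le2\psi(\xi),$$
so $\psi$ stays nonnegative. The star of an open facility $s$ grows at total rate at most $Y_s$, so for $s\notin S_0$ it stays below $\lambda^*U$. By Lemma 4(2), the cost stays below $c_1U/\epsilon$ for a suitable constant $c_1$.

Put $v=\sum_{e\in J}p_ev_e$. The moves have mean zero, so $J$ and its complement give $u\pm v/2\in\mathcal K$. Also $-u\in\mathcal K$, since $|u|\le1$. Averaging gives $\pm v/4\in\mathcal K$, and hence $|v|\le8$. Apply this to the moves with positive and with negative coordinate along each of two orthonormal axes. ∎

The large moves therefore have total rate at most $32/\eta=O^*(1)$. A move changes each of $\Phi$, $D$ and $V$ by $O(I_e)$, whether or not its facility is declared open. So omitting the large moves changes their drifts by $o(U)$, and each correction changes their values by $o(U)$.

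We use the following maximal inequality. Suppose a nonnegative process starts at $a$, and its conditional expected increments have upper bounds, fixed in advance and nonnegative, that sum to $a'$. Then it ever exceeds $L$ with probability at most $(a+a')/L$.

**Deviation.** A correction changes $|u|^2$ by $2\tau\langle u,b\rangle+\tau^2|b|^2\le-\tau\eta$. In a random step the small moves have drift $-b$, so the expected change is at most $(2\eta+32\eta)/|F|$. The quantity in the third abort test thus has total expected increase at most $34\eta T=\epsilon^9$. That test triggers with probability at most $\epsilon$.

**Cost.** For a suitable constant $c_2$, the quantity $\Phi+c_2\epsilon D$ has drift $o(U)$. It starts below $(h(1)+O(\epsilon))LP$ and always dominates the cost. This proves the bound on $\mathbb E[\Phi1_{\mathcal G}]$, and shows that the first test triggers with probability $O(\epsilon)$.

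**Stars.** Let $Q=\sum_{s\in S\setminus S_0}Y_s^2$. A random step increases $Q$ in expectation by at most
$$\frac1{|F|}\Big(2Q+\sum_ep_eI_e^2\Big)=\frac{2Q+o(U^2)}{|F|},$$
and a correction multiplies it by at most $4$. Divide $Q$ by the accumulated growth factors, whose product is at most $4^ge^{2T}$, and apply the maximal inequality. With probability $1-\epsilon$, we have $Q=o(U^2)$ throughout. This bound does not involve $\lambda^*$, so a suitable $\lambda^*=o(1)$ makes the second test trigger with probability at most $\epsilon$.

**The fractional remainder.** For a suitable constant $c_3$, the quantity $Z=V+c_3\epsilon^{-2}D$ has drift at most $-\epsilon Z/2+o(U)$. Runs that complete $T|F|$ random steps therefore contribute at most $e^{-\epsilon T/2}O(U/\epsilon^2)+o(U)=O(\epsilon^2)U$ to $\mathbb E[Z1_{\mathcal G}]$. If a run stops because the alive mass is at most $1$, then $D+V=o(U)$ by (1). ∎

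## D Proofs of Lemma 6 and Theorem 2

*Proof of Lemma 6.* Put $k'=k-|S_0|\ge1$ and $B=\sum_jB_j$.

**Relocation.** Replace each point $j$ by weighted *requests* of total weight $1$.

- If $\mu_j>1/2$, use one request, located at $j$ and having the flows of $j$.
- Otherwise, for each $s\in S\cup\{\bot\}$ use a request of weight $x_{sj}/(1-\mu_j)$. It has the alive flows of $j$ and flow $1-\mu_j$ to $s$. It is located at $s$, or at $j$ if $s=\bot$.

The weighted squared distances from the points to their requests sum to at most $B+2V$. Measured from the new locations, the flows cost at most $2D+4V$.

**Cancelling the deviation.** Since $-u/\epsilon^4\in\mathcal K$, some $\xi'\in\mathcal P$ has $u(\xi')$ within $\zeta$ of $-u/\epsilon^4$ in each coordinate. Mix the masses, and the flows of every request, with those of $\xi'$ in the ratio $1:\epsilon^4$. Then scale all flows, and all masses outside $S_0$, by $1-\zeta$.

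The mass outside $S_0$ is now at most $k'$, and the coverage exceeds $m-1$. The flows of the requests have cost
$$L=O(D+V+\epsilon^3U).$$
The flows of a request of $j$ have length at most $2\Lambda R_j$.

By Lemmas 1 and 3, we can split each facility outside $S_0$ into copies with two properties. Each request $a$ uses the whole mass of a set $F_a$ of copies, and no other copy. For any one copy, the requests using it have weighted sum of $R_j^2$ equal to $o(U)$. Add unused copies to make the total mass exactly $k'$.

The remaining flow of $a$, on $S_0\cup\{\bot\}$ and scaled to total $1$, is its *fallback*. Let $\phi_a$ and $b_a$ be the coverage and cost of the fallback, both zero if there is no such flow.

**Iterative rounding.** Let $\ell_{ai}$ be the distance from $a$ to copy $i$, rounded up to a power of two, with $0$ left unchanged. We maintain a family of disjoint sets of copies, called *bundles*, which is initially empty. Each request is *partial* or *full*, and initially all are partial.

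Consider the following linear program in masses $y\in[0,1]$ of total $k'$, in which every bundle has mass $1$.

- A partial request requires $y(F_a)\le1$. It covers $y(F_a)+(1-y(F_a))\phi_a$ and pays $\sum_{i\in F_a}y_i\ell_{ai}^2+(1-y(F_a))b_a$.
- A full request has *level* $\ell_a=\max_{i\in F_a}\ell_{ai}$ and inner set $N_a=\{i\in F_a:\ell_{ai}<\ell_a\}$. It requires $y(N_a)\le1$, covers $1$, and pays $\sum_{i\in N_a}y_i\ell_{ai}^2+(1-y(N_a))\ell_a^2$.

We minimize the weighted payment, keeping the weighted coverage at least its initial value. The initial optimum is at most $4L$.

Compute an optimal vertex. If the constraint of a partial request $a$ is tight, make $a$ full. If instead the constraint of a full request $a$ is tight, replace $F_a$ by $N_a$. In either case, if every bundle meeting $F_a$ has level above $\ell_a$, delete those bundles and add $F_a$ as a bundle of level $\ell_a$. The current solution stays feasible with the same payment. Repeat until no request constraint is tight, which takes polynomially many rounds.

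Every full request $a$ has a whole bundle within distance $5\ell_a$. Indeed, when $F_a$ last changed, it met a bundle of level at most $\ell_a$, possibly itself. A bundle's diameter is at most twice its level, and it is deleted only by an intersecting bundle of at most half its level. The distances therefore sum to at most $3\ell_a+\ell_a+\ell_a/2+\dots\le5\ell_a$.

Without the request and coverage constraints, the polytope fixes an integer sum on each part of a partition of the copies. The final vertex is a vertex of this polytope or lies on one of its edges. So it has no fractional copies, or exactly two, with sum $1$. In the latter case, move to the endpoint with larger coverage.

Let $C$ consist of $S_0$ and the copies of mass $1$. No request constraint was tight, so each partial request contains at most one open copy. Hence the coverage really exceeds $m-1$.

Consider a request whose set contained no fractional copy. If it is partial, it uses its fallback and costs its payment $b_a$. If it is full, its payment is $\ell_a^2$ and it costs at most $25\ell_a^2$. Every other request of a point $j$ costs $O^*(R_j^2)$, and these requests cost $o(U)$ in total. The requests thus cost at most $100L+o(U)$.

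**Returning to the points.** Use $(s+t)^2\le(1+\epsilon)s^2+(1+1/\epsilon)t^2$. We obtain a fractional selection of more than $m-1$ points of $X'$, whose cost to $C$ is at most
$$(1+\epsilon)(B+2V)+O(1/\epsilon)(L+o(U)).$$
The $m-1$ nearest points cost no more than this. At least $m$ points are selected to a positive extent, and each has $d(j,C)^2=O^*(R_j^2)=o(U)$. So the $m$th nearest point adds $o(U)$. Since $B\le\Phi$, the lemma follows. ∎

*Proof of Theorem 2.* Take the correct guess of $U$ and the triple from Lemma 2. By Lemmas 5 and 6, a run that does not abort has expected objective at most
$$f_0^{X_0}(S_0)+h(1)\,LP+O(\epsilon)U\le(h(1)+O(\epsilon))\,Opt .$$
By Markov's inequality, a run is within a further factor $1+\epsilon$ with probability $\Omega(\epsilon)$. Make $O(1/\epsilon)$ runs for every guess, output the best solution, and rescale $\epsilon$. ∎

## E Proofs of Theorem 1 and Corollary 1

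We verify Definition 2. The case $A=0$ is trivial, so scale to $A=1$. Fix $i$ and drop it from the notation. Put $\omega=\sqrt w$, $a=\omega d$ and $K=\kappa(t/r)$.

We have $t\le r\big(\theta+(1-\theta)\sqrt{1-K}\big)$, so Cauchy–Schwarz gives
$$(d+t)^2\le(d+r)\big(d+r-(1-\theta)rK\big). \tag{6}$$
After this substitution the bound on $\Psi$ is affine in $K$. It therefore suffices to check $K=0$ and $K=1$.

**Lemma 7.** *In every metric, the pair $\theta=1/2$, $h=4-2\nu-\nu^2/2+\nu^4/12$ is admissible, where $\nu=1-\mu$.*

*Proof.* The derivative in $\mu$ is $h'=2+\nu-\nu^3/3\in[2,8/3]$. So $h$ is increasing and concave, with $h(0)>1$ and $h(1)=4$. Expanding gives
$$(1+\mu)h+\mu h'-1=9\mu+\frac{\nu^3}6+\frac{\nu^4}2-\frac{\nu^5}{12}\ge9\mu .$$
It thus suffices to prove $\Psi\le6d^2+3$, whose expectation is $9$.

We have $1-\mu+\mu w=w+\nu(1-w)$, and also
$$h+\frac{\nu h'}2=4-\nu-\frac{\nu^4}{12}\le4,\qquad \mu h'+\frac{\nu h'}2\le\frac{(2-\nu)(2+\nu)}2\le2 .$$
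Hence $\Psi\le4d^2+2+G$, where
$$G=w\Big[(d+t)^2+\tfrac43(d^2+1)K-4d^2-2\Big].$$
We must show $G\le2d^2+1$.

First we bound $r$, using $d(i,l)\le d+d_l$.

- If $r\ge2d$, then $1-\kappa((d+d_l)/r)\le(d_l/(r-d))^2$. So $\omega(r-d)\le1$.
- If $r<2d$, then $w\le\mathbb E_l((2d_l+2d-r)/r)^2$. Minkowski's inequality gives $\omega r\le2+2d-r$.

In both cases
$$\omega r\le a+1+s,\qquad s=\frac{(a-1)_+(1-\omega)}{1+\omega}.$$
If $s>0$, then $d\ge a>1$ and $4a+2+s\le5a+1\le3(1+\omega)d$. So in all cases
$$s(4a+2+s)\le3(a-1)_+(d-a)\le\tfrac34(d-1)_+^2. \tag{7}$$

For $K=0$, (6) and (7) give
$$G\le(2a+1+s)^2-4a^2-2w\le2d^2+1-2(d-\omega)^2+\tfrac34(d-1)_+^2\le2d^2+1 .$$
For $K=1$, they give
$$G\le\tfrac12(2a+1+s)(3a+1+s)-\tfrac83a^2-\tfrac23w\le\tfrac13a^2+\tfrac52a+\tfrac12-\tfrac23w+\tfrac34(d-1)_+^2 .$$
Using $a\le d$ and $\frac43a-\frac23w\le\frac23d^2$, this is at most $d^2+\frac76d+\frac12+\frac34(d-1)_+^2$. Finally, $d^2-\frac76d+\frac12$ is always positive, and it is at least $(d-1)^2$ for $d\ge1$. So $G\le2d^2+1$. ∎

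**Lemma 8.** *In Euclidean space, the pair $\theta=1/10$, $h=3/2+2\mu$ is admissible.*

*Proof.* Here $(1+\mu)h+\mu h'-1=\frac12+\frac{11}2\mu+2\mu^2\ge\mu(6+2\mu)$. Since $\Psi$ is affine in $\mu$, it suffices to prove $\mathbb E\Psi\le6$ at $\mu=0$ and $\mathbb E\Psi\le8$ at $\mu=1$.

Place $j$ at the origin. Let $p$ be the position of $i$, let $\bar p=\mathbb E\,p$, and put
$$\sigma^2=\mathbb E_l\,d(i,l)^2=d^2+1-2\langle p,\bar p\rangle .$$
Then $\sigma^2\ge1-\|\bar p\|^2$ and $\mathbb E\sigma^2=2-2\|\bar p\|^2$. Since $1-\kappa(t)\le t^2$, we have $\omega r\le\sigma$. By (6),
$$w(d+t)^2\le(a+\sigma)(a+\sigma-0.9\,\sigma K).$$

*The case $\mu=0$.* Here $\Psi=w(d+t)^2+\frac32(d^2-a^2)+(d^2+1)K$.

- For $K=0$, the bound $(a+\sigma)^2\le\frac52a^2+\frac53\sigma^2$ gives $\Psi\le\frac52d^2+\frac53\sigma^2$.
- For $K=1$, the bound $(a+\sigma)(a+0.1\sigma)\le\frac32a^2+0.705\,\sigma^2$ gives $\Psi\le\frac52d^2+1+0.705\,\sigma^2$.

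As $1\le\sigma^2+\|\bar p\|^2$, both are at most $\frac52d^2+\frac74\sigma^2+\|\bar p\|^2$. The expectation of this is at most $6$.

*The case $\mu=1$.* Put $\pi=\frac72d^2+2$ and $f=d^2/(\frac52d^2+2)\in[0,\frac25]$.

- For $K=0$, we get $\Psi\le\pi+\sigma^2+2\omega d\sigma-w(\frac52d^2+2)\le\pi+(1+f)\sigma^2$.
- For $K=1$, we get $\Psi\le\pi+0.1\sigma^2+1.1a\sigma-1.5a^2\le\pi+\sigma^2$.

So
$$\mathbb E\Psi\le\tfrac{15}2+\mathbb E[f(d^2+1)]-2\big\langle\bar p,\ \mathbb E[(1+f)p]\big\rangle .$$
The function $f(d^2+1)=\frac25d^2+\frac15f$ is concave in $d^2$, so its expectation is at most $4/9$. Since $|f-\frac15|\le\frac15$, the last term is at most $-2.4\|\bar p\|^2+0.4\|\bar p\|\le1/60$. The total is below $8$. ∎

*Proof of Theorem 1.* Apply Theorem 2 to Lemmas 7 and 8. ∎

*Proof of Corollary 1.* The $k$-median objective for a metric $d_0$ is the $k$-means objective for the metric $d=\sqrt{d_0}$. Squared distances in $d$ obey the triangle inequality. So in Appendix B, and hence in Definition 2, we may replace $(d_i+t_i)^2$ by $d_i^2+t_i^2$.

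Take the constant function $h=1+\theta^{-2}$. If $\kappa(d(i,l)/r_i)<1$, then $d_l^2>\theta^2r_i^2-d_i^2$. Hence $w_i(\theta^2r_i^2-d_i^2)\le A$, and $\Psi_i\le hd_i^2+(h-1)A$. Therefore
$$\mu\,\mathbb E\Psi_i\le\mu(2h-1)A\le((1+\mu)h-1)A .$$
Choosing $\theta$ close to $1$ gives the ratio $2+\epsilon$. ∎
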